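\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent\emph{Proof} --- }
\newcommand{\qed}{\hfill$\square$\medskip}

\title{A mass gap generated by Kaluza--Klein modes\\ in pure lattice Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract} --- \emph{We prove the Hosotani mechanism for the $SU(N)$ Wilson action on $\Z^d\times K$, where $d\geq3$ and the fiber $K$ is a finite complex. For every $K$, the weakly coupled theory selects the flat connections on $K$ which minimize the one-loop potential. If these minima are irreducible, smooth and nondegenerate, each phase has a mass gap, and we determine its exact asymptotics. We construct such fibers for all $N$ and $d$. This gives pure gauge theories with four infinite dimensions which are massless in every classical vacuum and massive at every sufficiently weak coupling.}\\

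H\'elein \cite{helein} showed that a gauge field on the total space of a principal bundle may be allowed to depend freely on the fiber variable, because the field equations restore equivariance. He asked whether an elastic mechanism taking the place of the equivariance constraint could produce a mass after quantization, and he pointed to Kaluza--Klein theories as a natural setting. The classical side of this program has since been developed (see \cite{helein2}). Here we study the quantum question.

We use Wilson's lattice action, with inverse coupling $\beta$, on the total space $\Z^d\times K$ of a fibration with finite fiber $K$. The mixed components of the curvature, which Lagrange multipliers set to zero in \cite{helein}, now cost a finite elastic energy. Neither equivariance nor normalization is imposed, the fiber need not be the structure group, and there is no matter field. The classical vacua are the flat connections $\rho$ on $K$. Their deformations are massless scalar fields, and each generator of the stabilizer of $\rho$ gives a massless gauge field.

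In 1983 Hosotani \cite{hosotani} proposed that the modes which vary along the fiber lift this degeneracy. Their zero-point energy is a function $V(\rho)$, known for a circle from finite temperature theory \cite{gpy}. Its minimum should be the true vacuum, and its Hessian should give the masses of the scalars. This is the basis of gauge--Higgs unification. To our knowledge it has been supported only by perturbative and numerical computations \cite{cossu,ik,kr}.

Mass gaps for lattice gauge fields have been proved at strong or partly strong coupling \cite{os,szz,shen}, for finite groups \cite{ac}, and with a Higgs field which gives a mass already at the classical level \cite{os} (see \cite{chatterjee,ryz} for scaling limits). For spin systems, the selection of a ground state by a one-loop free energy was proved by Biskup, Chayes and Kivelson \cite{bck}. Their method gives long range order but no gap; the gap is studied numerically and perturbatively in \cite{kgr}.

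We prove three statements, for all $d\geq3$ and $N\geq2$. First, for \emph{every} fiber $K$, the infinite volume limits of the theory concentrate near the minima of $V$ when $\beta$ is large (Theorem \ref{selection}). Second, suppose that these minima are irreducible, smooth and nondegenerate. Then each limit is a finite mixture of phases, each phase belongs to a minimum $\rho$, and its mass gap is
\[
 \frac{m_\rho+o(1)}{\sqrt\beta},\qquad
 m_\rho^2=\hbox{the least eigenvalue of the Hessian of $V$ at }\rho .
\]
This is our main result (Theorem \ref{main}). It concerns all local gauge invariant observables, in infinite volume and at fixed $\beta$. Third, the hypothesis holds for an explicit fiber whose classical vacua form a connected family containing the trivial connection (Theorem \ref{example}). For this fiber the quantum fluctuations destabilize the vacuum with massless gluons and leave no massless excitation. Toroidal fibers behave in the opposite way.

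So the answer to H\'elein's question is positive in this model. The phases we obtain are Higgs phases and the fiber remains discrete. We make no claim about the mass gap on $\Z^4$ itself or in the continuum.

The difficulty is that the mass is absent from the action, which is not convex near its minima. We integrate out the interiors of boxes whose side is a power of $\log\beta$. This is large enough for $V$ to appear and small enough for Laplace's method. The weight of a box then splits exactly into a log-concave part and a rare remainder, and a coupling argument removes the remainder without loss in the decay rate. Reducible minima, where part of the gauge group survives, are not covered by our mass gap theorem.

\section{Geometric preliminaries}

\subsection{Gauge fields on the total space}
Fix $d\geq 3$ and $G=SU(N)$, $N\geq2$, with center $Z$ and Lie algebra $\g$. Matrices carry the Hilbert--Schmidt norm. Let $K$ be a finite connected 2-complex: a graph with vertex set $K_0$ and edge set $K_1$, loops being allowed, together with faces attached along closed paths. Set $\cA=G^{K_1}$ and $\cG=G^{K_0}$.

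A gauge field on $\Z^d\times K$ consists of an element $A_x\in\cA$ for each site $x\in\Z^d$ and an element $U_b\in\cG$ for each edge $b$ of $\Z^d$. Its action is
\[
 S=\frac12\sum_p|\mathrm{hol}_p-1|^2=\sum_p(N-\operatorname{Re}\operatorname{tr}\mathrm{hol}_p),
\]
where $p$ runs over all 2-cells, or \emph{plaquettes}, of the product. For $A\in\cA$ we denote by $\bar A$ the constant field $A_x=A$, $U_b=1$.

On $(\Z/2^k\Z)^d\times K$ consider the probability measure proportional to $e^{-\beta S}$ times the Haar measure. A \emph{periodic state} is a weak limit point of these measures as $k\to\infty$. It is a Gibbs measure, invariant under translations and gauge transformations, and reflection positive in the coordinate hyperplanes.

An \emph{observable} is a bounded measurable gauge invariant function of finitely many links. We write $g_x$ for the translate of an observable $g$ by $x$. The \emph{mass gap} $m(\mu)$ of a state $\mu$ is the supremum of the $m\geq0$ such that, for all observables $f,g$,
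\[
 |\Cov_\mu(f,g_x)|\leq C_{f,g}\,e^{-m|x|_\infty},\qquad\forall x\in\Z^d .
\]

\subsection{Flat connections and the one-loop potential}
Let $\cF\subset\cA$ be the compact set of flat connections. For $\rho\in\cF$, the linearized gauge action and the linearized curvature form a complex $C^0\stackrel{D_0}{\to}C^1\stackrel{D_1}{\to}C^2$ of $\g$-valued cochains on $K$, with $\ell^2$ norms. Put
\[
 \Delta_0=D_0^*D_0,\qquad \Delta_1=D_0D_0^*+D_1^*D_1,\qquad \cH=\ker\Delta_1 .
\]
With $\omega(k)=\sum_{i=1}^d(2-2\cos k_i)$, the \emph{one-loop potential} is
\begin{equation}\label{V}
 V(\rho)=\frac12\int_{[0,\pi]^d}\Big[(d-2)\log\det(\omega+\Delta_0)+\log\det(\omega+\Delta_1)\Big]\frac{dk}{\pi^d}-V_* .
\end{equation}
It is continuous and $\cG$-invariant. The constant $V_*$ is chosen so that $\min_\cF V=0$.

A minimizer $\rho$ of $V$ is called \emph{regular} if:
\begin{enumerate}
\item it is irreducible, i.e.\ $D_0$ is injective (its stabilizer is then $Z$, by Schur's lemma);
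\item near $\rho$, $\cF$ is a submanifold with tangent space $\ker D_1$ at $\rho$;
\item the Hessian $V''$ of $V$ at $\rho$ is positive definite on $\cH$.
\end{enumerate}
By the first two conditions the ranks of $\Delta_0$ and $\Delta_1$ are constant on $\cF$ near $\rho$. Hence, up to a fixed multiple of $\log\omega$, the integrand of (\ref{V}) is smooth in $(k,\rho)$ there, and the third condition makes sense. We let $m_\rho^2$ be the least eigenvalue of $V''$ on $\cH$, with $m_\rho=+\infty$ if $\cH=0$.

\subsection{Coordinates near regular minimizers}\label{coordinates}
Suppose that all minimizers are regular. They form finitely many orbits $\cG\rho_1,\dots,\cG\rho_J$, and we write $m_j=m_{\rho_j}$.

Let $\Sigma_j$ be a small neighborhood of $\rho_j$ in $\{e^\alpha\rho_j;\ \alpha\in\ker D_0^*\}$. The tubes $\mathcal T_j=\cG\Sigma_j$ are disjoint and diffeomorphic to $(\cG/Z)\times\Sigma_j$. The set $\cF\cap\Sigma_j$ is a graph over $\cH$, tangent to $\cH$. So $\Sigma_j$ has coordinates
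\[
 A=\exp\big(\theta+\gamma(\theta)+h\big)\rho_j,\qquad \theta\in\cH,\quad h\in\operatorname{im}D_1^*,\quad\gamma(\theta)=O(|\theta|^2),
\]
in which $\cF=\{h=0\}$. The curvature of $A$ is of size at least $c|h|$.

The \emph{unitary gauge} is defined as follows. At each site with $A_x\in\mathcal T_j$, apply a measurably chosen gauge transformation which brings $A_x$ into $\Sigma_j$. Then write $U_b=z_b\hat U_b$, where $z_b\in Z$ and $\hat U_b$ lies in a fundamental domain of $Z$ in $\cG$ containing a neighborhood of $1$. Let $\sigma=dz$, a $Z$-valued 2-cochain on $\Z^d$. Every observable is a function of finitely many of the variables
\[
 \xi=(A_x,\hat U_b,\sigma).
\]
A field is \emph{in the $j$-th chart} on some region if, on that region, $A_x\in\Sigma_j$, $\sigma=1$ and $\hat U_b=e^{a_b}$ with $a_b\in C^0$ near $0$. Its coordinates are then $(\theta_x,h_x,a_b)$. In these coordinates the image of the Haar measure is a product of smooth positive densities.

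\section{Towards an effective action}
In this section $K$ is arbitrary.

\subsection{Boxes and scales}
Throughout, $\beta$ is large and $o(1)$ refers to $\beta\to\infty$. The letters $C,c$ denote positive constants independent of $\beta$, also when they are exponents. Put $\lambda=\log\beta$, let $n$ be the power of $2$ in $[\lambda^{10},2\lambda^{10})$, and set
\[
 R=n^{d-1}\lambda^2,\qquad \eta=\lambda^{-1},\qquad s=\lambda^{-3}.
\]
A quantity is \emph{tiny} if it is $O(\beta^{-1/2}\lambda^C)$.

A \emph{box} is a translate $B$ of $[0,n]^d$ by $n\Z^d$. The union of the boundaries $\partial B$ is the \emph{skeleton}. We share the term of each plaquette equally between the boxes above which it lies, so that $S=\sum_BS_B$. For a field $Y$ on $\partial B\times K$, let $W(Y)$ be the Haar integral of $e^{-\beta S_B}$ over the other links of $B\times K$. This function is continuous and gauge invariant. The law of the field on the skeleton has weight $\prod_BW$.

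\subsection{Integration inside a box}
Let $\mathbb D_0,\mathbb D_1$ be the linearized gauge action and curvature at $\bar\rho$, on cochains of $B\times K$ which vanish on $\partial B\times K$. Let $\Box_0,\Box_1$ be the corresponding Laplacians and set
\[
 V_n(\rho)=\tfrac12\log\det\Box_1-\log\det\Box_0-n^dV_* .
\]
This complex is the tensor product of the relative complex of $(B,\partial B)$ with $C^\bullet$. Hence
\[
 \Box_0=\Delta_0^B+\Delta_0,\qquad \Box_1=(\Delta^B_1+\Delta_0)\oplus(\Delta^B_0+\Delta_1).
\]
The eigenvalues of $\Delta_0^B$ are the $\omega(\pi k/n)$ with $1\leq k_i<n$. The operator $\Delta_1^B$ has $d$ blocks with the same eigenvalues, except that $k_i=0$ is also allowed in the $i$-th block. All these are at least $cn^{-2}$. Since $\omega$ is monotone in each variable, comparison of sums and integrals gives, uniformly on $\cF$,
\begin{equation}\label{riemann}
 V_n=n^dV+O(n^{d-1}\log n).
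\end{equation}
Near a regular minimizer the derivatives in $\rho$ are Riemann sums of smooth functions. So (\ref{riemann}) also holds there for the first two derivatives.

\begin{lemm}\label{laplace}
There is a number $\kappa=O(n^d\lambda)$ such that $H:=-\log W-\kappa$ has the following properties.
\begin{enumerate}
\item[(a)] $H(\bar\rho)=V_n(\rho)+o(1)$, uniformly in $\rho\in\cF$.
\item[(b)] If $H(Y)\leq R$ then, up to a gauge transformation, $Y$ is at a tiny distance from $\bar A$, for some $A$ with tiny curvature. Moreover there is $\rho\in\cF$ with $\dist(A,\rho)\leq\beta^{-c}$ and $V(\rho)\leq C\lambda^{-8}$.
\end{enumerate}
\end{lemm}
\pf Using gauge transformations at the interior sites $x$, we may fix $U_b=1$ on the edges $b=(x-e_1,x)$ without changing $W$. We call this the tree gauge. In this gauge:
\begin{quote}
$(*)$ if $Y$ is within $\delta$ of $\bar A$ and all plaquette holonomies are within $\delta$ of $1$, then all links are within $n^C\delta$ of $\bar A$.
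\end{quote}
Indeed one passes from plaquette to plaquette in the direction $e_1$, starting from the face $x_1=0$. The remaining edges, which end on the face $x_1=n$, are reached in the direction $e_2$.

Write the free links as $\exp(u/\sqrt\beta)\bar A$. Let $L_A$ be the differential at $\bar A$ of the plaquette holonomies with respect to these links. The linear version of $(*)$ gives $|u|\leq n^C|L_\rho u|$ for $\rho\in\cF$.

Since $\Box_1$ is invertible, $\ker\mathbb D_1=\operatorname{im}\mathbb D_0$. The projection of the free cochains onto $(\operatorname{im}\mathbb D_0)^\perp$ has the same Jacobian as the projection of $\operatorname{im}\mathbb D_0$ onto the tree cochains. The latter is $(\det\Box_0)^{-1/2}$, because $\mathbb D_0$ followed by restriction to the tree is unitriangular. Hence
\begin{equation}\label{fp}
 \tfrac12\log\det L_\rho^*L_\rho=V_n(\rho)+n^dV_* .
\end{equation}

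Fields with $\beta S_B>n^d\lambda^2$ contribute at most $e^{-n^d\lambda^2}$ to $W$. If $Y=\bar\rho$, the other fields have $|u|\leq\lambda^C$ by $(*)$, and on this ball $\beta S_B=\frac12|L_\rho u|^2+o(1)$. The Gaussian integral and (\ref{fp}) give (a), with $\kappa$ independent of $\rho$.

If $H(Y)\leq R$, then $W(Y)\gg e^{-n^d\lambda^2}$. So $Y$ has an extension whose plaquette holonomies are all at a tiny distance from $1$. An axial gauge on $B$ puts this extension at a tiny distance from $\bar A$, where $A$ is its value at a corner. \L ojasiewicz's inequality bounds $\dist(A,\cF)$ by a constant times a positive power of the curvature of $A$. This gives $\rho\in\cF$ with $\dist(A,\rho)\leq\beta^{-c}$.

Again only $|u|\leq\lambda^C$ matters, and there $\beta S_B\geq\frac12|f+L_Au|^2-o(1)$ for some $f$ independent of $u$. As $L_A-L_\rho=O(\beta^{-c})$, the ratio of $\det L_A^*L_A$ to $\det L_\rho^*L_\rho$ is $1+o(1)$. Thus $H(Y)\geq V_n(\rho)-o(1)$, and (\ref{riemann}) gives $V(\rho)\leq CRn^{-d}\leq C\lambda^{-8}$.\qed

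\subsection{The selection of the vacuum}
A box is \emph{calm} if its boundary field satisfies $H\leq R$, and \emph{rough} otherwise.

\begin{prop}
In every periodic state $\mu$, for every finite set $\Gamma$ of boxes,
\begin{equation}\label{peierls}
 \mu(\hbox{all boxes of $\Gamma$ are rough})\leq p^{|\Gamma|},\qquad p:=e^{-R/2}.
\end{equation}
\end{prop}
\pf We follow the scheme of \cite{bck}. Consider a large torus made of $T$ boxes. Its measure is reflection positive in the hyperplanes of the skeleton, since it is symmetric and the two halves are conditionally independent. Roughness is invariant under these reflections. The chessboard estimate \cite{fils} therefore bounds the probability in (\ref{peierls}) by the power $|\Gamma|/T$ of the probability that all boxes are rough.

The integral of $\prod_Be^{-H}$ over this last event is at most $e^{-RT}$. To bound the full integral from below, keep each link of the skeleton within $\beta^{-2}$ of $\bar\rho$, where $V(\rho)=0$. Then $H=H(\bar\rho)+o(1)$ in each box. By Lemma \ref{laplace} and (\ref{riemann}), the full integral is at least $\exp(-Cn^{d-1}\lambda T)\geq e^{-RT/2}$. The event in (\ref{peierls}) is open, so the bound passes to the limit.\qed

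Together with Lemma \ref{laplace}(b), this proves our first result.

\begin{theo}\label{selection}
Let $K$ be any finite connected 2-complex and let $\mathcal N\subset\cA$ be a neighborhood of the set of minimizers of $V$. For large $\beta$, every periodic state satisfies $\mu(A_0\notin\mathcal N)\leq e^{-(\log\beta)^2}$.
\end{theo}

\section{The effective action near a regular minimizer}
In this section and the next, all minimizers of $V$ are assumed to be regular.

\subsection{The variables on the skeleton}
We use the variables $\xi$ of Paragraph \ref{coordinates} on the skeleton, and write $\xi_B$ for those on $\partial B$. Since $\partial B$ is simply connected, $W$ is a function of $\xi_B$. We set $W=0$ if $\sigma$ is not a coboundary on $\partial B$.

In any Gibbs state of the gauge field, $\xi$ is a Gibbs field with weight $\prod_BW(\xi_B)$ relative to a product measure. The only point to check is that $\sigma$ obeys no hidden constraint. Suppose that $\sigma$ and $\sigma'$ are coboundaries on each $\partial B$ and differ on a finite set. Their ratio extends box by box to a finitely supported 2-cocycle on $\Z^d$. As $d\geq3$, this is the coboundary of a finitely supported 1-cochain. Multiplying $z$ by that cochain exchanges $\sigma$ for $\sigma'$ and preserves the Haar measure.

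\subsection{Expansion of the action of a box}
Fix $j$. For a field $\zeta=(\theta,h,a)$ on $B$ in the $j$-th chart, put $\zeta^\sharp=(\nabla\theta,h,a)$. For $t\in\cH$ let $\bar t$ be the constant field $(t,0,0)$; we regard $V_n$ as a function of $t$. Let $Q_t$ be the quadratic part of $S_B$ at $\bar t$. The spaces $\cH$, $\operatorname{im}D_1^*$ and $\operatorname{im}D_0$ are orthogonal, so, with the boundary weights of $S_B$ understood,
\begin{equation}\label{Q0}
 2Q_0(\zeta)=\sum|D_1h|^2+\sum\big(|\nabla\theta|^2+|\nabla h|^2+|D_0a|^2\big)+\sum|da|^2 .
\end{equation}
Each term of $S_B$ is smooth and nonnegative, and it vanishes with the nearby components of $\zeta^\sharp$. Hence, for $t$ and $|\zeta|_\infty$ near $0$ and $k\leq 2$,
\begin{equation}\label{Qt}
 Q_t(\zeta)\geq c|\zeta^\sharp|^2,\qquad|\partial_t^kQ_t(\zeta)|\leq C|\zeta^\sharp|^2,\qquad |S_B-Q_0|\leq C|\zeta|_\infty Q_0 .
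\end{equation}

For boundary coordinates $y$, let $q_t(y)$ be the minimum of $Q_t$ over all extensions of $y$. Put $q=q_0$ and let $\hat y$ be the minimizing extension for $t=0$. Let $t(y)$ be the value of $\theta$ at the lowest corner of $B$. Then $q_t\geq cq$ and, for $k\leq2$,
\begin{equation}\label{q}
 |\partial^k_tq_t|\leq Cq,\qquad n^{-C}|y-\overline{t(y)}|^2\leq q(y)\leq C|y|^2,\qquad|\hat y|_\infty\leq C|y|_\infty .
\end{equation}
The first bound follows from (\ref{Qt}) by differentiating the linear equation for the minimizer. The second follows by summing gradients along paths and by extending $y$ by zero. For the third, the component $\theta$ of $\hat y$ obeys the maximum principle. On $(h,a)$ the form $Q_0$ has finite range and spectrum in $[c,C]$, so its inverse on the interior variables decays exponentially, by the Neumann series.

\begin{lemm}\label{expansion}
\begin{enumerate}
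\item[(a)] Fix $C_0$. Write $y=\bar t+w/\sqrt\beta$ with $t=t(y)$. If $|t|\leq s$ and $q(w)\leq\lambda^{C_0}$, then
\[
 H(y)=q_t(w)+V_n(t)+r(t,w),\qquad\|r\|_{C^2}\leq\beta^{-1/3}.
\]
\item[(b)] If $|y|_\infty\leq s$, then $H(y)\leq(1+Cs)\beta q(y)+V_n(0)+Csn^d$.
\item[(c)] The boundary field of a calm box lies in one of the charts, whose index we call its \emph{type}. It satisfies $|y|_\infty\leq s/2$ and $\beta q(y)\leq\eta n^d$.
\end{enumerate}
\end{lemm}
\pf (a) Use the tree gauge and the variables $u$ around $\bar t$. Insert a smooth cutoff which equals $1$ for $|u|\leq\lambda^{C_1}$ and $0$ for $|u|\geq2\lambda^{C_1}$. By $(*)$, where the cutoff differs from $1$ we have $\beta S_B\geq\lambda^{C_2}$, and $C_2$ is as large as we wish if $C_1$ is large. So the complementary integral and its first two derivatives in $(t,w)$ are at most $\beta^C\exp(-\lambda^{C_2})$. This is negligible compared with the main term, which is at least $\exp(-C\lambda^{C_0}-Cn^d\lambda)$.

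On the support of the cutoff, Taylor's formula gives $\beta S_B=P_t(w,u)+\hbox{error}$. Here $P_t$ is quadratic, and the error and its first two derivatives in $(t,w)$ are tiny. The same derivatives of $P_t$ are at most $\lambda^C$, and the Haar density is constant up to a tiny relative error. Thus $W$ is a constant times $\int e^{-P_t}du$, times a factor whose $C^2$ distance to $1$ is tiny. By gauge invariance $\min_uP_t=q_t(w)$, and (\ref{fp}) gives the determinant.

(b) Restrict $W(y)$ to the fields which lie in the chart on all of $B$, with coordinates $\hat y+u$, where $u$ vanishes on $\partial B$ and $|u|_\infty\leq s$. By (\ref{Qt}) and (\ref{q}),
\[
 S_B\leq(1+Cs)\big(q(y)+Q_0(u)\big).
\]
For $y=0$, these fields carry at least half of $W(0)$, by $(*)$, and they satisfy $S_B\geq(1-Cs)Q_0(u)$. The reference densities in the two integrals differ by a factor at most $e^{Csn^d}$. So do the two Gaussian integrals, whose mass is concentrated on tiny $u$. Hence $H(y)\leq H(0)+(1+Cs)\beta q(y)+Csn^d$, and Lemma \ref{laplace}(a) applies.

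(c) In Lemma \ref{laplace}(b), regularity puts $\rho$ within $C\lambda^{-4}$ of an orbit $\cG\rho_j$. The unitary gauge is smooth modulo $Z$ on $\mathcal T_j$. So the boundary field is in the $j$-th chart, $|\theta|\leq C\lambda^{-4}$, and $\nabla\theta$, $h$, $a$ are tiny. Now (a) applies, and with (\ref{riemann}) it gives $\beta q(y)\leq CR\leq\eta n^d$.\qed

\subsection{A convex part and a rare remainder}
We measure a variation $v$ of the boundary coordinates by
\begin{equation}\label{norm}
 \|v\|_B^2=2\beta q(v)+n^d\,V''\big(t(v),t(v)\big).
\end{equation}
This is the quadratic form of a massive field. The boundary carries $O(n^{d-1})$ variables, so (\ref{q}) gives
\begin{equation}\label{normbounds}
 cn|v|^2\leq\|v\|_B^2\leq C\beta|v|^2 .
\end{equation}

\begin{prop}\label{split}
There is a decomposition $e^{-H}=w_0+w_1+\dots+w_J$ into nonnegative functions of $\xi_B$ with the following properties. On a calm box of type $j$, only $w_j$ is nonzero. For $j\geq1$, $w_j$ vanishes outside the set $\{|y|_\infty\leq s\}$ of the $j$-th chart. On this set $w_j=e^{-H_j}$, and uniformly
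\begin{equation}\label{convex}
 H_j''(y)(v,v)=(1+o(1))\|v\|_B^2 .
\end{equation}
\end{prop}
\pf Put $E=\beta q(y)$ and $H^\flat=(1+\eta)E+V_n(t(y))$. Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
 H_j=H^\flat+\chi\Big(\frac{E}{\eta n^d}\Big)\Phi,\qquad\Phi=H-H^\flat .
\]
If $E\leq\eta n^d$, then $H_j=H$. If $E\geq\eta n^d$, then $H\leq H^\flat$ by Lemma \ref{expansion}(b), because $s=o(\eta^2)$ and $|V_n(t)-V_n(0)|\leq Csn^d$. So $H_j\geq H$ everywhere, and the remainder $w_0$ is nonnegative. It vanishes on calm boxes by Lemma \ref{expansion}(c).

The function $H^\flat$ satisfies (\ref{convex}), by the differentiated form of (\ref{riemann}). Where $E\leq2\eta n^d$, Lemma \ref{expansion}(a) gives $\Phi=\beta(q_t-q)(y)-\eta E+r$. Differentiate along $v$ with $\|v\|_B=1$, so that $|t(v)|\leq Cn^{-d/2}$. By (\ref{q}),
\begin{align*}
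 |\Phi|&\leq C\eta E+1\leq C\eta^2n^d,\\
 |\Phi'|&\leq C(\eta\sqrt E+En^{-d/2})+1\leq C\eta n^{d/2},\\
 |\Phi''|&\leq C(\eta+\sqrt E\,n^{-d/2}+En^{-d})\leq C\sqrt\eta .
\end{align*}
The first two derivatives of the cutoff factor are at most $C(\eta n^d)^{-1/2}$ and $C(\eta n^d)^{-1}$. So the second derivative of the product is $O(\sqrt\eta)$.\qed

Given $\xi$, we give each box independently the \emph{label} $i\in\{0,\dots,J\}$ with probability $w_ie^H$. The joint weight of $\xi$ and the labels is then $\prod_Bw_{\mathrm{label}(B)}(\xi_B)$.

From now on we also include in $H_j$ the share of $B$ in minus the logarithm of the reference density. This changes its Hessian by $O(|v|^2)$, so (\ref{convex}) still holds, by (\ref{normbounds}).

\subsection{The influence of the boundary}
Let $\Lambda$ be a cube of boxes of side at most $\beta$. Condition all its labels to be $j$, and freeze a set of variables which includes all those on $\partial\Lambda$. The free variables then have a density proportional to $\exp(-\sum_{B\subset\Lambda}H_j)$ on a product of Euclidean balls. Put
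\[
 \ell=\lceil\sqrt\beta\,\lambda^2/n\rceil .
\]

\begin{lemm}\label{mixing}
Fix $0<m<m_j$ and put $\varepsilon=\beta^Ce^{-m\lambda^2}$, with $C$ large enough. Let $\nu,\nu'$ be two such laws, with the same frozen variables, whose frozen values differ only on $\partial\Lambda$.
\begin{enumerate}
\item[(a)] If $F$ is a 1-Lipschitz function of variables at distance at least $n(\ell-1)$ from $\partial\Lambda$, then $|\nu(F)-\nu'(F)|\leq\varepsilon$.
\item[(b)] If $B$ is at distance at least $n\ell$ from $\partial\Lambda$, the two laws of $\xi_B$ differ by at most $\varepsilon$ in total variation.
\end{enumerate}
\end{lemm}
\pf We use exponential weights, as in \cite{hs}. Changing the values one face at a time, we may assume that they differ on a single face of $\Lambda$. Let $\varphi$ be $m/\sqrt\beta$ times the distance to the hyperplane of this face.

Let $\mathsf H_B$ be any average of Hessians of $H_j$ in a box $B$. We claim that
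\begin{equation}\label{weighted}
 \mathsf H_B(e^\varphi v,e^{-\varphi}v)\geq|v|^2 .
\end{equation}
To prove this we may add a constant to $\varphi$, so that it vanishes at the lowest corner of $B$. Let $t=t(v)$. Since $|\varphi|\leq mn/\sqrt\beta$ on $B$, (\ref{q}) and (\ref{normbounds}) give
\[
 \|e^{\pm\varphi}v-(v\pm\varphi\bar t)\|_B=o(\|v\|_B).
\]
By (\ref{Q0}),
\[
 \|\varphi\bar t\|_B^2\leq2\beta Q_0(\varphi\bar t)=m^2n^d|t|^2\leq(m/m_j)^2\|v\|_B^2 .
\]
So the left side of (\ref{weighted}) is at least $(1-m^2/m_j^2-o(1))\|v\|_B^2$, which proves the claim.

For $\nu$ and $\nu'$, run the stationary Langevin diffusions with normal reflection in the product of balls \cite{tanaka}, driven by the same Brownian motion. Let $\delta$ be the difference of the two fields, frozen variables included, and let $v=e^\varphi\delta$. Each ball is convex, so reflection can only decrease the norm of each component of $\delta$. The difference of the drifts is $-\sum_B\mathsf H_B\delta$, with Hessians averaged along the segment joining the two fields. By (\ref{weighted}),
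\[
 d\,\tfrac12|v_{\rm free}|^2\leq\big(-|v|^2+\beta^C|v_{\rm frozen}|\,|v|\big)d\tau ,
\]
where $\tau$ is the time. Since $\varphi=0$ where the frozen values differ, $|v_{\rm frozen}|\leq\beta^C$. So $|v|\leq\beta^C$ for large $\tau$, and (a) follows.

For (b), the gradient of the logarithm of the density of $\xi_B$ is a conditional expectation given $\xi_B$. The function being averaged is $\beta^C$-Lipschitz and depends only on the boxes which touch $B$. Apply (a) with $\xi_B$ also frozen. After enlarging $C$, the logarithm of the ratio of the two densities has oscillation at most $\varepsilon$.\qed

\section{The mass gap}
We identify boxes with points of $\Z^d$ and measure their distances in the maximum norm. A \emph{cluster} of a set of boxes is a connected component for the relation of touching.

\subsection{The phases}
Assume (\ref{peierls}). There are at most $C^k$ connected sets of $k$ boxes containing a given box. So almost surely all rough clusters are finite, and each box is enclosed by only finitely many of them. The exterior boundary of a finite cluster is connected \cite{timar}. Hence the boxes which neither belong to a rough cluster nor are enclosed by one form a single infinite connected set, the \emph{sea}. A given box is outside the sea with probability at most $Cp$. Calm boxes which touch have the same type, so the sea has a type $\mathsf J$.

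Let $\mu$ be a periodic state and let $\mathcal I$ be the $\sigma$-algebra of events invariant under translation by $ne_1$. Then (\ref{peierls}) also holds conditionally on $\mathcal I$ (compare \cite{bk}). Indeed, by the ergodic theorem, the conditional probability $X$ that $\Gamma$ is rough is the frequency of rough translates of $\Gamma$. Most $k$-tuples of translates are disjoint, so $\mu(X^k)\leq p^{k|\Gamma|}$ for all $k$, and $X\leq p^{|\Gamma|}$.

It follows that $\mathsf J$ is almost surely the type of the majority of the boxes along the positive $x_1$-axis. So it is a tail variable, measurable in the half-space $x_1\geq0$. By definition it is invariant under $n\Z^d$ and under the reflection $x_1\mapsto-x_1$.

For each $j$ with $\mu(\mathsf J=j)>0$, define the \emph{phase} $\mu_j=\mu(\,\cdot\,|\,\mathsf J=j)$. By the above, it is a gauge invariant Gibbs state which is invariant under $n\Z^d$, is reflection positive in $x_1=0$, and satisfies (\ref{peierls}).

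\subsection{The lower bound on the gap}
\begin{prop}\label{decay}
Fix $0<m'<m_j$ and let $\beta$ be large. There is at most one gauge invariant Gibbs state which satisfies (\ref{peierls}) and has $\mathsf J=j$ almost surely. Its mass gap is at least $m'/\sqrt\beta$.
\end{prop}
\pf Let $\mu,\mu'$ be two such states, possibly equal. We couple them by an exploration in the spirit of \cite{bm}. Choose $m\in(m',m_j)$ for Lemma \ref{mixing}, and $\alpha\in(0,1)$ with $(1-\alpha)m>m'$.

\emph{The coupling.} Take a large cube $\Omega$ of boxes. Sample the variables and labels of all boxes outside $\Omega$, independently in the two copies, and \emph{mark} these boxes. As long as there is an unsampled box $B$ at distance exactly $\ell+1$ from the marked set, choose one and do the following.
\begin{enumerate}
\item Reveal in both copies the labels of all boxes within distance $\ell$ of $B$. Mark every box where one of the two labels differs from $j$.
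\item If step 1 marked nothing, sample $\xi_B$ in both copies by an optimal coupling. If the results differ, call $B$ a \emph{failure} and mark it.
\end{enumerate}
Each copy is always drawn from its own law, conditioned on what has been revealed about it. Each round marks or samples a new box, so the procedure stops.

In step 2, the cube $\Lambda$ of radius $\ell$ around $B$ contains no marked box. So all its labels are $j$, and its known variables agree in the two copies except possibly on $\partial\Lambda$. Average Lemma \ref{mixing}(b) over the unknown values on $\partial\Lambda$. Given the past, the probability of a failure is then at most $\varepsilon$. Thus $k$ given boxes are all failures with probability at most $\varepsilon^k$.

At the end, let $I$ be the set of boxes at distance at least $\ell+2$ from the marked set. Every box outside $I$ which touches $I$ has been sampled and is unmarked. All variables and labels revealed in $I$ agree in the two copies. By the Gibbs property the two conditional laws on $I$ coincide. We complete the coupling so that the copies agree on $I$.

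\emph{Chains.} We estimate the probability that a given box $B_0$ is not in $I$. Let $\mathcal R$ be the set of boxes which are rough in at least one copy. By (\ref{peierls}), $k$ given boxes all lie in $\mathcal R$ with probability at most $2^kp^{k/2}$. A box marked in step 1 is outside the sea of one copy. So it lies in the smallest rectangle containing some cluster of $\mathcal R$.

An \emph{object} is a failure or a cluster $\Gamma$ of $\mathcal R$; distances to $\Gamma$ are measured to its rectangle. We give a failure the length $\ell+1$, and a cluster the length $2\ell+1+|\Gamma|$.

Each failure is within $\ell+1$ of an earlier mark, and each mark from step 1 is within $2\ell+1$ of an earlier mark. If $B_0\notin I$, follow these marks back from $B_0$ and erase repetitions. We obtain a chain of distinct objects, linked by gaps of at most $2\ell+1$, of total length at least $\dist(B_0,\Omega^c)-\ell-1$.

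A prescribed chain with $k$ failures and with clusters of total size $k'$ has probability at most
\[
 \min\big(\varepsilon^k,(4p)^{k'/2}\big)\leq\varepsilon^{(1-\alpha)k}(4p)^{\alpha k'/2}.
\]
Next to an object of size $i'$, an object of size $i$ can be placed in at most $(\ell ii')^dC^i$ ways. So in counting chains we may charge a factor $\ell^dC^i$ to each object of size $i$. Give each object the further weight $\exp(m'n\cdot\hbox{length}/\sqrt\beta)$. Since $n\ell/\sqrt\beta=\lambda^2+o(1)$, the sum over one object is at most
\[
 C\ell^d\varepsilon^{1-\alpha}e^{m'\lambda^2}+\ell^de^{C\lambda^2}\sum_{i\geq1}\big(Ce^{-\alpha R/4}\big)^i=o(1).
\]
Summing over the number of objects gives, with $C_\beta$ depending on $\beta$,
\begin{equation}\label{chain}
 \mathbb P(B_0\notin I)\leq C_\beta\exp\big(-m'n\dist(B_0,\Omega^c)/\sqrt\beta\big).
\end{equation}

\emph{Consequences.} Given the skeleton, the interiors of the boxes are independent, with the same laws in all Gibbs states. So we may replace an observable $f$ by its conditional expectation, which is a function of finitely many $\xi_B$. Letting $\Omega$ grow in (\ref{chain}) gives $\mu(f)=\mu'(f)$, hence $\mu=\mu'$.

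Now let $g$ depend only on boxes outside $\Omega$, and denote by a prime the values in the second copy. The two exteriors were drawn independently, so $g$ is independent of $f'$. Thus $\Cov_\mu(f,g)=\mathbb E[(f-f')g]$, and (\ref{chain}) gives the decay rate $m'/\sqrt\beta$ in lattice units.\qed

In particular $\mu_j$ does not depend on the periodic state from which it was obtained. On gauge invariant events the phases are mixing, so they are the ergodic components of $\mu$ under $n\Z^d$. Unit translations therefore permute them. They fix each phase, because $\mu_j(A_0\in\mathcal T_j,\ A_{e_i}\in\mathcal T_j)\geq1-Cp$. So $\mu_j$ is translation invariant.

\subsection{The upper bound on the gap}
\begin{prop}\label{upper}
If $m_j<\infty$, then $m(\mu_j)\leq(m_j+o(1))/\sqrt\beta$.
\end{prop}
\pf Let $e\in\cH$ be a unit eigenvector of $V''$ with eigenvalue $m_j^2$. Put $L=n\ell$ and define the observable
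\[
 X=\sum_{x\in\{0\}\times[0,L)^{d-1}}\langle e,\theta_x\rangle ,
\]
where $\theta_x=0$ if $A_x\notin\mathcal T_j$. Let $X_k$ be its translate by $kne_1$.

Let $\Lambda$ be the cube of boxes of radius $3\ell$ around the origin. Except with probability $\beta^Cp$, all its boxes are calm of type $j$. The quantities below are at most $\beta^C$, so this exception contributes less than any power of $\beta^{-1}$. We work on the event that all labels in $\Lambda$ are $j$, and write $\mathbf H=\sum_{B\subset\Lambda}H_j$ and $\|v\|^2=\sum_{B\subset\Lambda}\|v\|_B^2$.

The function $X_2-X$ is linear. On a variation $v$ it is a sum of $2nL^{d-1}$ gradients of the component $\theta$ of $\hat v$. By (\ref{Q0}), (\ref{norm}) and the Cauchy--Schwarz inequality, its square is at most $2nL^{d-1}\|v\|^2/\beta$.

The Brascamp--Lieb inequality \cite{bl} states that, if $\mathbf H''\geq Q>0$ on a convex domain, a linear function $F$ has variance at most $\sup_vF(v)^2/Q(v)$. We apply it given the values on $\partial\Lambda$, using (\ref{convex}). By Lemma \ref{mixing}(a), the conditional mean varies with these values by at most $\beta^C\varepsilon$. Hence
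\begin{equation}\label{increment}
 \Var(X_2-X)\leq(1+o(1))\,2nL^{d-1}/\beta .
\end{equation}

Next take the variation $v=(\psi e,0,0)$, where
\[
 \psi(x)=\big(e^{-m_j|x_1|/\sqrt\beta}-e^{-\lambda}\big)_+
 \Big(1-\frac{\dist((x_2,\dots,x_d),[0,L]^{d-1})}{\lambda\sqrt\beta}\Big)_+ .
\]
It vanishes on $\partial\Lambda$. We have $\partial_vX=(1+o(1))L^{d-1}$ and, since $q\leq Q_0$,
\[
 \|v\|^2\leq(1+o(1))\sum_{x\in\Z^d}\big(\beta|\nabla\psi|^2+m_j^2\psi^2\big)=(2+o(1))\,m_j\sqrt\beta\,L^{d-1}.
\]
Let $\chi$ be a smooth function of the variables inside $\Lambda$, with values in $[0,1]$ and gradient at most $\beta^C$. We take it equal to $1$ when $|y|_\infty\leq s/2$ and to $0$ when $|y|_\infty\geq3s/4$. It equals $1$ when all boxes are calm, so the terms containing its derivatives are negligible. Integration by parts gives
\[
 \mathbb E\big[\chi\,(X-\mathbb EX)\,\partial_v\mathbf H\big]=(1+o(1))L^{d-1},\qquad
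 \mathbb E\big[\chi\,(\partial_v\mathbf H)^2\big]=(1+o(1))\|v\|^2 .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{variance}
 \Var X\geq(1-o(1))\,\frac{L^{d-1}}{2m_j\sqrt\beta}.
\end{equation}

Put $c_k=\Cov(X,X_k)$. Then (\ref{increment}) and (\ref{variance}) give
\[
 c_2/c_0\geq1-(2+o(1))\,nm_j/\sqrt\beta .
\]
Reflection positivity gives $c_{2k}\geq0$ and $c_{k+k'}^2\leq c_{2k}c_{2k'}$. So $k\mapsto c_{2k}$ is log-convex, and $c_{2k}\geq c_0(c_2/c_0)^k$ for all $k$. This is the required bound.\qed

\subsection{Conclusion}
Propositions \ref{decay} and \ref{upper} give the main result.

\begin{theo}\label{main}
Let $d\geq3$ and $N\geq2$. Let $K$ be a finite connected 2-complex such that all minimizers of $V$ are regular, with orbits $\cG\rho_1,\dots,\cG\rho_J$. For every sufficiently large $\beta$ there are translation invariant Gibbs states $\mu_j$, indexed by a nonempty subset of $\{1,\dots,J\}$, such that every periodic state of the $SU(N)$ Wilson theory on $\Z^d\times K$ is a convex combination of them. Each $\mu_j$ has a positive mass gap, and
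\[
 \sqrt\beta\;m(\mu_j)\longrightarrow m_{\rho_j}
\]
as $\beta\to\infty$ through values for which $\mu_j$ occurs. If $J=1$, the measures on the tori converge to $\mu_1$.
\end{theo}

\section{The fiber and gauge symmetry breaking}
The nonzero spectrum of $\Delta_1$ is the union of those of $\Delta_0$ and $D_1^*D_1$. So, up to a constant,
\begin{equation}\label{V2}
 V=\frac12\int_{[0,\pi]^d}\Big[(d-1)\log\det(\omega+\Delta_0)+\log\det(\omega+D_1^*D_1)\Big]\frac{dk}{\pi^d}.
\end{equation}

\subsection{Fibers which preserve the symmetry}
For $\omega>0$, expand $\log\det(\omega+\Delta_0)$ in powers of the adjacency part of $\Delta_0$. The result is a constant minus a sum of terms $\operatorname{tr}\Ad\rho(\gamma)$, with positive coefficients, over all closed paths $\gamma$. It is minimal exactly when all holonomies are central.

If $K$ is a graph, then $D_1=0$. If $K$ is the 2-skeleton of a cubical torus, then $\Delta_1$ is a direct sum of copies of $\Delta_0$. In both cases Theorem \ref{selection} shows that the selected vacua have central holonomy, as predicted in \cite{hosotani2}. This is a quantum counterpart of the dynamical equivariance of \cite{helein}.

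\subsection{Fibers which break it}
The second term of (\ref{V2}) can overcome the first. Start from the bouquet of two loops $a,b$, with free fundamental group $\mathbb F$. Let $P=\sum_i\epsilon_iw_i$ be an element of the group ring $\Z[\mathbb F]$, with $\epsilon_i=\pm1$. By \emph{attaching $P$} we mean adding two loops $u,v$ and two faces, with boundaries
\[
 u\qquad\hbox{and}\qquad v^{-1}\prod_iw_iu^{\epsilon_i}w_i^{-1}.
\]
This does not change the homotopy type. Let $K_M$ be obtained by attaching $M$ times each of
\[
 P_1=a^N-1,\quad P_2=b^N-1,\quad P_3=aba^{-1}b^{-1}-1,\quad P_4=\sum_{0\leq i,k<N}a^ib^k .
\]
A flat connection on $K_M$ equals $1$ on all the new loops. So $\cF=G\times G$ is connected, and $\dim\cH\geq N^2-1$ at each of its points. Every classical vacuum therefore has massless fields.

\begin{theo}\label{example}
Let $d\geq3$ and $N\geq2$, and let $M$ be large enough. Then all minimizers of $V$ on $K_M$ are regular. Hence, for every sufficiently large $\beta$, each phase of pure $SU(N)$ Yang--Mills theory on $\Z^d\times K_M$ has mass gap $(m_\rho+o(1))/\sqrt\beta$, with $0<m_\rho<\infty$. For $N=2$ there is a single phase.
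\end{theo}
\pf Let $P(\rho)=\sum_i\epsilon_i\Ad\rho(w_i)\in\operatorname{End}\g$. On the two faces attached with $P$,
\[
 D_1\alpha=\big(\alpha_u,\ P(\rho)\alpha_u-\alpha_v\big).
\]
This does not involve $\alpha_a$ or $\alpha_b$, so $\ker D_1=T_\rho\cF$. The corresponding block of $\omega+D_1^*D_1$ has determinant $\det\big((1+\omega)^2+\omega P(\rho)^*P(\rho)\big)$. The new loops do not change $\Delta_0$. So by (\ref{V2}), up to a constant, $V=V^0+Mf$, where $V^0$ is the potential of the bouquet and
\[
 f(\rho)=\sum_{i=1}^4\frac12\int_{[0,\pi]^d}\log\det\Big(1+\frac{\omega}{(1+\omega)^2}P_i(\rho)^*P_i(\rho)\Big)\frac{dk}{\pi^d}\geq0 .
\]

The function $f$ vanishes exactly where all $P_i(\rho)$ do. The first three conditions say that $\Ad\rho$ factors through the finite group $(\Z/N\Z)^2$. Then $N^{-2}P_4(\rho)$ is the projection onto the invariant vectors of $\g$, so the fourth says that $\rho$ is irreducible. Zeros exist: take for $\rho(a)$ and $\rho(b)$ scalar multiples of the diagonal matrix of $N$-th roots of unity and of the cyclic permutation matrix.

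At a zero, the Hessian of $f$ is a positive multiple of $\sum_i|dP_i|^2$. A tangent vector to $\cF$ is a $\g$-valued cocycle on $\mathbb F$. Suppose that it annihilates $dP_1,dP_2,dP_3$. As $\g$ has no center, it vanishes on $a^N$, $b^N$ and $aba^{-1}b^{-1}$. It thus descends to $(\Z/N\Z)^2$, and is a coboundary since this group is finite. So the zeros of $f$ form finitely many orbits, and $f$ is nondegenerate transversally to them.

The function $V^0$ is continuous on $\cF$ and smooth near irreducible connections. Hence $f+V^0/M$ tends to $f$ uniformly, and in $C^2$ near these orbits. For large $M$ its minimizers lie near them, are irreducible, and are transversally nondegenerate. There is at most one minimizing orbit near each orbit of zeros. Theorem \ref{main} now applies, with $\dim\cH=N^2-1$.

If $N=2$, at a zero of $f$ the maps $\Ad\rho(a)$ and $\Ad\rho(b)$ are half-turns about orthogonal axes. So $(\rho(a),\rho(b))$ is conjugate to the pair of unit quaternions $(\mathbf i,\mathbf j)$, and $J=1$.\qed

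\begin{thebibliography}{99}

\bibitem{ac} A. Adhikari, S. Cao, \emph{Correlation decay for finite lattice gauge theories at weak coupling}, Ann. Probab. 53 (2025).

\bibitem{bm} J. van den Berg, C. Maes, \emph{Disagreement percolation in the study of Markov fields}, Ann. Probab. 22 (1994), 749--763.

\bibitem{bck} M. Biskup, L. Chayes, S. A. Kivelson, \emph{Order by disorder, without order, in a two-dimensional spin system with $O(2)$ symmetry}, Ann. Henri Poincar\'e 5 (2004), 1181--1205.

\bibitem{bk} M. Biskup, R. Koteck\'y, \emph{Forbidden gap argument for phase transitions proved by means of chessboard estimates}, Commun. Math. Phys. 264 (2006), 631--656.

\bibitem{bl} H. J. Brascamp, E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

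\bibitem{chatterjee} S. Chatterjee, \emph{A scaling limit of $SU(2)$ lattice Yang--Mills--Higgs theory}, arXiv:2401.10507.

\bibitem{cossu} G. Cossu et al., \emph{Hosotani mechanism on the lattice}, arXiv:1311.0079.

\bibitem{fils} J. Fr\"ohlich, R. Israel, E. H. Lieb, B. Simon, \emph{Phase transitions and reflection positivity. I}, Commun. Math. Phys. 62 (1978), 1--34.

\bibitem{gpy} D. J. Gross, R. D. Pisarski, L. G. Yaffe, \emph{QCD and instantons at finite temperature}, Rev. Mod. Phys. 53 (1981), 43--80.

\bibitem{helein} F. H\'elein, \emph{Multisymplectic formulation of Yang--Mills equations and Ehresmann connections}, Adv. Theor. Math. Phys. 19 (2015), 805--835.

\bibitem{helein2} F. H\'elein, \emph{A note on Kaluza--Klein theories}, arXiv:2611.30285.

\bibitem{hs} B. Helffer, J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. 74 (1994), 349--409.

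\bibitem{hosotani} Y. Hosotani, \emph{Dynamical mass generation by compact extra dimensions}, Phys. Lett. B 126 (1983), 309--313.

\bibitem{hosotani2} Y. Hosotani, \emph{Dynamical gauge symmetry breaking by Wilson lines in the electroweak theory}, arXiv:hep-ph/0504272.

\bibitem{ik} N. Irges, F. Knechtli, \emph{Non-perturbative gauge-Higgs unification: symmetries and order parameters}, arXiv:1312.3142.

\bibitem{kgr} S. Khatua, M. J. P. Gingras, J. G. Rau, \emph{Pseudo-Goldstone modes and dynamical gap generation from order-by-thermal-disorder}, arXiv:2301.11948.

\bibitem{kr} F. Knechtli, E. Rinaldi, \emph{Extra-dimensional models on the lattice}, arXiv:1605.04341.

\bibitem{os} K. Osterwalder, E. Seiler, \emph{Gauge field theories on a lattice}, Ann. Physics 110 (1978), 440--471.

\bibitem{ryz} F. Rajasekaran, O. Yakir, Y. Zhou, \emph{Gaussian limits of lattice Higgs models with complete symmetry breaking}, arXiv:2603.24555.

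\bibitem{shen} H. Shen, \emph{Anisotropic lattice Yang--Mills: mass gap at semi-strong couplings}, arXiv:2611.39042.

\bibitem{szz} H. Shen, R. Zhu, X. Zhu, \emph{A stochastic analysis approach to lattice Yang--Mills at strong coupling}, Commun. Math. Phys. 400 (2023), 805--851.

\bibitem{tanaka} H. Tanaka, \emph{Stochastic differential equations with reflecting boundary condition in convex regions}, Hiroshima Math. J. 9 (1979), 163--177.

\bibitem{timar} \'A. Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. 141 (2013), 475--480.

\end{thebibliography}
\end{document}
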